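\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\topmargin -.15in \textheight 9in \numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\KK}{{\mathbb K}}
\newcommand{\CP}{{\mathbb P}}
\newcommand{\Ga}{{\mathbb G}_a}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
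\newcommand{\PP}{{\mathfrak p}}
\newcommand{\dd}{{\mathfrak d}}
\newcommand{\sg}{{}^{\sigma}\!}
\DeclareMathOperator{\Sht}{Sht}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\reg}{reg}

\title{$K_1$ of products of moduli spaces of shtukas\\
and Rankin--Selberg $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\pi$ and $\pi'$ be cuspidal automorphic representations of $GL_n$
and $GL_m$ over a global function field. We construct an element of
$K_1$ of the product of the moduli spaces of Drinfeld shtukas of ranks
$n$ and $m$, whose regulators along the graphs of the powers of
Frobenius are the coefficients of the $(S,T)$-modified Rankin--Selberg
$L$-function of $\pi\times\pi'$. This is an analogue of Beilinson's
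theorem on products of modular curves which holds in all ranks, over
every function field, and with no local condition on $\pi$ or $\pi'$.

\vspace{.1in}

{\bf Math. Subj. Class. Num.}: 11G09, 11G40, 11F70, 19E15.
\end{abstract}

\section{Introduction}

Consider an abelian extension of a global function field, with group
$G$, and a completely split place $w$ of it. Deligne and Hayes
(\cite{ta}, \cite{ha}) proved that the extension contains a function
$\varepsilon$ such that, for every character $\chi$ of $G$,
\begin{equation}\label{stark}
L_{S,T}(0,\chi)=\sum_{\gamma\in G}\chi(\gamma)\,
\mathrm{ord}_w(\gamma\varepsilon).
\end{equation}
Here $S$ and $T$ are the usual auxiliary sets of places. This formula
has been developed in two directions. Beilinson's conjectures \cite{be}
replace $\chi$ by a motive and $\varepsilon$ by a class in motivic
cohomology. One of his basic examples is an element of $K_1$ of a product of
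two modular curves, which computes a value of a Rankin--Selberg
$L$-function. Anderson (\cite{an1}, \cite{an2}), following Coleman,
obtains $\varepsilon$ from a function of two variables. The divisor of
that function lies on graphs of powers of Frobenius, and its
multiplicities are all the coefficients of the $L$-function.

The purpose of this paper is to combine the two, for the Rankin--Selberg
convolution of any two cusp forms. Let $K$ be the function field of a
curve $C$ over $\F_q$, let $\Lambda=\mathrm{Spec}(K\otimes_{\F_q}K)$ and
let $\KK$ be the function field of $\Lambda$. The closed points of
$\Lambda$ are the curves in $C\times C$ which dominate both factors.
Among them are the graphs $\Gamma_i$, $i\in\ZZ$, of the powers of
Frobenius. Fix $n\geq2$ and $1\le m\le n$, and put $D=n+m-2$. Let
$Y_\KK$ be the product over $\KK$ of the moduli stacks of Drinfeld shtukas
of ranks $n$ and $m$ and level $N$. It is smooth of dimension $2D$. The
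boundary of a class $\Xi\in H^{2D+1}_\M(Y_\KK,\Q(D+1))$ at $\Gamma_i$
determines an automorphic function $\reg_i(\Xi)$ on $GL_n\times GL_m$
(section~7.2). We prove the following.

\begin{thm}\label{main}
Let $\pi$ and $\pi'$ be unitary cuspidal automorphic representations of
$GL_n(\A)$ and $GL_m(\A)$. Let $T=\{v_1\}$, where $v_1$ is a place at
which both are unramified. For every sufficiently large finite set of
places $S$ not containing $v_1$, there exist a level $N$ with support
$S\cup T$, forms $\phi\in\pi$ and $\phi'\in\pi'$ of level $N$, and an
element
\[
\Xi\in H^{2D+1}_\M(Y_\KK,\Q(D+1))\otimes\Q(\mu_p)
\]
whose boundary vanishes at all closed points of $\Lambda$ other than the
$\Gamma_i$, such that
\begin{equation}\label{formula}
\sum_{i\in\ZZ}\langle\reg_i(\Xi),\phi\otimes\phi'\rangle\,q^{-is}
=L_{S,T}\Bigl(s-\frac D2,\pi\times\pi'\Bigr).
\end{equation}
Here $L_{S,T}(s)=L_{v_1}(s-1)^{-1}\prod_{v\notin S}L_v(s)$.
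\end{thm}

The general conjectures predict such an element, for the following
reason, which we give only as motivation. By \cite{la2} the pair
$(\pi,\pi')$ contributes $\rho\boxtimes\rho^\vee$ to the middle
cohomology of $Y_\KK$, where $\rho$ is the tensor product of the two
Galois representations. This has a Tate class over each $\Gamma_i$, and
these classes map to the powers of Frobenius in
$H^1(\rho)\otimes H^1(\rho^\vee)$. By the Cayley--Hamilton theorem the
$L$-function gives a homological relation among them, and this should
come from a rational equivalence.

In \cite{cs} Consani and Sreekantan treated two Drinfeld modular curves
of square-free level over $\F_q(t)$; see also \cite{sr}. Kondo and Yasuda
\cite{ky} treated the standard $L$-function on Drinfeld modular
varieties, and P\'al \cite{pal} treated $K_2$ of Drinfeld modular curves.
These results concern a single value of the $L$-function, and forms which
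are Steinberg at a fixed place $\infty$. We remove the condition at
$\infty$ by letting the pole of the shtuka move. In particular our
varieties are larger than theirs, and Theorem~\ref{main} does not
formally contain their statements. \'Alvarez \cite{al} extended
Anderson's relation to the standard $L$-function on Drinfeld modular
varieties for $\F_q[t]$.

We use several ideas from other work. Horocycles were introduced by
Drinfeld \cite{dr} and studied by L.~Lafforgue \cite{la1} and Varshavsky
\cite{va}. The cycles against which we measure boundaries underlie the
creation and annihilation operators of V.~Lafforgue \cite{vl}. For
$m=n-1$ and trivial level, the cohomology classes of the cycles of
section~5 were studied by Liu and Wang (\cite{lw}, \cite{wa}), and
Lemma~\ref{flop} is a counterpart for cycles of their Clifford relation.
Proposition~\ref{unit} is an explicit instance of the Fourier duality of
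special cycles found in \cite{fk}.

Section~3 collects what we need about shtukas. In section~4 we prove the
main new ingredient: a Gelfand--Graev idempotent of the mirabolic group
annihilates all the Chow groups of a horocycle. This takes the place of
the Manin--Drinfeld theorem. Every generic representation has a vector on
which this idempotent acts as the identity, and for this reason no local
hypothesis is needed.

Section~5 introduces the Rankin--Selberg cycle and, for $m=n$, a modular
unit. In section~6 we choose test vectors and compute the zeta integral.
In section~7 we trivialize the cycle in two ways, using horocycles of two
opposite kinds. The difference is $\Xi$, and its regulator comes from a
flop between the two integral models in which the trivializations are
unramified. Section~8 completes the proof and shows that the total
regulator has a large image.

Our result is an existence theorem, as Beilinson's is. We do not prove
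that the regulator is injective, and we do not compute boundaries along
the curves $\{v\}\times C$ and $C\times\{v\}$.

\section{Notation}

\begin{itemize}
\item[-] $C$: a smooth projective geometrically connected curve over
$\F_q$, of characteristic $p$, with canonical bundle $\Omega$ and
$q$-Frobenius $F$.
\item[-] $K$, $\A$: its function field and ad\`eles. At a place $v$ we
write $K_v\supset\OO_v\supset\PP_v$.
\item[-] $\Lambda$, $\KK$: as above. A point of $\Lambda$ is written
$(x,y)$. Neither $x$ nor $y$ lies over a closed point of $C$.
\item[-] $\Gamma_i$: the point $y=F^ix$ if $i\ge0$, and $x=F^{-i}y$ if
$i\le0$.
\item[-] $R$: the local ring of $\Lambda$ at the diagonal $\Gamma_0$.
\item[-] $\sg\cE$: the pull-back of a sheaf on $C\times X$ by
$\mathrm{id}\times\mathrm{Frob}_X$.
\item[-] $N$: a non-zero effective divisor on $C$, with ring of functions
$\OO_N$.
\item[-] $\cB_n=GL_n(K)\backslash GL_n(\A)/K(N)$: the groupoid of rank $n$
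bundles $\cE_g$ on $C$ trivialized along $N$. The lattices of $\cE_g$ are
$g_v\OO_v^n$, so $|\det g|=q^{\deg\cE_g}$.
\item[-] $e_i$, $e_i^\vee$: the standard column and row vectors.
\item[-] $U$, $P$: the upper unipotent subgroup of $GL_n$, and the
stabilizer of $e_n^\vee$.
\item[-] $l=\min(m+1,n)$, and $w$: the permutation matrix which fixes
$e_1,\dots,e_m$ and reverses $e_{m+1},\dots,e_n$. Thus $we_n=e_l$.
\item[-] $\psi_0$: a non-trivial additive character of $\F_q$.
\end{itemize}

Our stacks are Deligne--Mumford and locally of finite type over their
base. A \emph{cycle} is a locally finite linear combination of integral
closed substacks. A \emph{chain} is a locally finite linear combination of
pairs $(V,f)$, with $V$ an integral closed substack and $f$ a non-zero
rational function on $V$; the pairs are multiplicative in $f$.
Coefficients lie in $\Q(\mu_p)$. The group $CH$ is the group of cycles
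modulo divisors of chains, as in \cite{vi}.

\section{Preliminaries on shtukas}

\subsection{The two models}

Let $X$ be a scheme over $\Lambda$. A \emph{diagram} is a pair of maps of
vector bundles on $C\times X$
\[
\cE\xrightarrow{\;j\;}\cE^+\xleftarrow{\;t\;}\sg\cE
\]
which are isomorphisms away from the graphs of $x$ and $y$. We denote it
by $\cE$. A bundle on $C$ gives a diagram with $j=t=\mathrm{id}$. We call a
diagram \emph{constant} if $j$ and $t$ are isomorphisms. A constant
diagram comes, \'etale locally on $X$, from a bundle on $C$, and so do
morphisms between constant diagrams.

A diagram is a \emph{shtuka} if $\coker j$ and $\coker t$ are line bundles
on the graphs of $y$ and $x$ respectively. A level structure is an
isomorphism $\iota:\OO_{N\times X}^n\to\cE|_{N\times X}$ with
$j\iota=t\,\sg\iota$. Let $\Sht_n^+$ be the stack of shtukas of rank $n$
with level structure. Define $\Sht_n^-$ in the same way with
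\[
\cE\xleftarrow{\;t\;}\cE^-\xrightarrow{\;j\;}\sg\cE .
\]
Duality exchanges $\Sht_n^+$ with $\Sht_n^-$ and $x$ with $y$. Away from
$\Gamma_0$ the two stacks are identified by $\cE^-=\cE\cap\sg\cE$. The
group $GL_n(\OO_N)$ acts on both by $\iota\mapsto\iota\gamma$.

Both stacks are smooth over $\Lambda$ of relative dimension $2n-2$.
Replacing $N$ by a multiple gives a finite \'etale Galois cover; we call
this \emph{raising the level}. An open substack defined by bounding the
Harder--Narasimhan slopes of $\cE$ above and below will be called
\emph{bounded}. It becomes a quasi-projective scheme after raising the
level. For these facts, and the one on constant diagrams, see \cite{dr},
\cite[Ch.~I]{la1} and \cite[Prop.~2.16]{va}. We put
\[
B=\Sht_m^+,\qquad Y^\pm=\Sht_n^\pm\times_\Lambda B .
\]
The common generic fibre of $Y^+$ and $Y^-$ is $Y_\KK$.

\subsection{Trivial shtukas}

Let $\cT^\pm\subset\Sht^\pm_n$ be the closed substack on which $j$ and $t$
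identify $\cE$ with $\sg\cE$. It lies over $\Gamma_0$. It is fibred over
$\cB_n$, and its fibre at $g$ is the projective space $\CP_g^\pm$, of
dimension $n-1$, of upper or lower modifications of $\cE_g$ at $x$.

\begin{lem}\label{blow}
The blow-ups of $\Sht_n^\pm$ along $\cT^\pm$ coincide, and the exceptional
divisor has fibre $\CP_g^+\times\CP_g^-$ at $g$. The normal bundle of
$\CP_g^\pm$ in the fibre over $\Gamma_0$ has top Chern class of degree
$(-1)^{n-1}n$.
\end{lem}

\begin{proof}
The smooth substack $\cT^+$ has codimension $n$, and it is the zero scheme
of the map $\beta:\cE|_x\to\coker t$ induced by $j$. So the blow-up
classifies the line quotients of $\cE|_x$ through which $\beta$ factors.
To give such a quotient is to give $\cE^-$ contained in both $\cE$ and
$\sg\cE$. This description is self-dual.

On $\CP_g^+$ we have $\coker t\cong\OO(-1)$, so the normal bundle in
$\Sht_n^+$ is $\OO(-1)^n$. The fibre over $\Gamma_0$ has trivial normal
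bundle. Hence the total Chern class in question is $(1-h)^n$, where $h$ is the
hyperplane class.
\end{proof}

\subsection{The partial Frobenius}

The rule
\[
\Fr:\ (\cE\to\cE^+\leftarrow\sg\cE)\longmapsto
(\cE^+\leftarrow\sg\cE\to\sg\cE^+)
\]
defines an endomorphism of the generic fibre of $\Sht_n^+$. It covers
$(x,y)\mapsto(x,Fy)$, raises $\deg\cE$ by one, and commutes with
$GL_n(\OO_N)$. Its composite with the analogous map for $x$ is the
Frobenius, so it is a finite universal homeomorphism.

A fibre of $\Fr$ classifies the subsheaves $\cE$ of colength one in a given
$\cE^+$ for which $\sg\cE$ is prescribed. It is therefore a fibre of the
Frobenius of the $n$-dimensional variety $\CP(\cE^+)$, and $\Fr$ has degree
$q^n$. Acting on both factors we get an endomorphism $\Fr$ of $Y_\KK$, of
degree $q^{D+1}$ for the same reason. On cycles and on chains $\Fr_*$ is
bijective, and $\Fr^*=q^{D+1}\Fr_*^{-1}$.

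\subsection{Constant quotients}

\begin{lem}\label{hom}
The functor of morphisms between two diagrams over $X$ is finite and
unramified over $X$.
\end{lem}

\begin{proof}
We may assume that $X$ is quasi-compact. For large $r$, a map between the
underlying bundles is determined, on every fibre, by its restriction to
$rN$. So restriction is a closed immersion into the scheme of morphisms
between the restricted diagrams. That scheme is finite \'etale, since $j$
and $t$ are isomorphisms along $rN$.
\end{proof}

For the rest of this section we work over a field or a local ring of
$\Lambda$ whose spectrum contains no $\Gamma_i$ with $i<0$.

\begin{lem}\label{image}
At a geometric point, the image of a morphism from a shtuka
$\cE$ to a constant diagram $\cQ$ is constant. In a family, the morphism is
surjective on an open and closed subset.
\end{lem}

\begin{proof}
Let $I\subset I^+\supset\sg I$ be the images of the three bundles. They
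have the same saturation $\bar I$ in $\cQ$, so $\sg\bar I=\bar I$. Suppose
that $I\ne I^+$. Then $I^+/I$ has length one and lies at $y$. Comparing
degrees, $I^+/\sg I$ has length one and lies at $x$. The effective divisor
$\dd$ of $\bar I/I^+$ therefore satisfies
\[
\sg\dd+Fy=\dd+x .
\]
If $Fy\neq x$, then $\dd=\dd'+Fy$ with $\dd'$ effective, and
$\sg\dd'+F^2y=\dd'+x$. This process stops, so $x=F^iy$ for some $i\ge1$,
which is excluded. Hence $I=I^+=\sg I$.

Surjectivity is an open condition. If it fails at some point, then by the
first part the composite with a constant quotient $\cQ\to k(v)$ vanishes
there, for some closed point $v$ of $C$. The morphisms $\cE|_v\to k(v)$ form
an \'etale scheme, so the composite vanishes in a neighbourhood.
\end{proof}

Let $\cS_k(c)$ be the stack of shtukas $\cE\in\Sht_n^+$ with an exact
sequence of diagrams
\[
0\to\cK\to\cE\to\cQ\to0,
\]
where $\cQ$ is constant of rank $k$ with all Harder--Narasimhan slopes at
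most $c$. Then $\cK$ is a shtuka of rank $n-k$. In particular $\cS_n(c)$ is
empty. The submodule $\iota^{-1}(\cK|_N)$ is stable under $\sigma$, so it
comes from a free direct summand $W\subset\OO_N^n$, which is locally constant.
Write $\cS_k(c)=\coprod_W\cS_W$. Let $\M_W$ be the stack of pairs
$(\cK,\cQ)$ with level structures by $W$ and $\OO_N^n/W$.

\begin{lem}\label{strata}
\begin{itemize}
\item[(a)] The map $\cS_k(c)\to\Sht_n^+$ is finite and unramified.
\item[(b)] The map $\cS_W\to\M_W$ is smooth and of finite type, of relative
dimension $k$. Hence $\cS_k(c)$ has relative dimension $2n-2-k$ over the base.
\item[(c)] Let $(\cK,\cQ)$ be a geometric point of $\M_W$ at which there is
no non-zero morphism of diagrams $\cK\to\cQ\otimes\Omega(N)$. Then the fibre
is a gerbe, with finite band, over an affine space.
\end{itemize}
\end{lem}

\begin{proof}
(a) Over a bounded open substack the slopes of $\cQ$ are also bounded below,
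so only finitely many bundles $\cQ$ on $C$ occur. Apply Lemmas~\ref{hom}
and~\ref{image} to each of them, and divide by $\Aut\cQ$.

(b) Choose a complement of $W$. A point of the fibre is then an extension of
$\cQ$ by $\cK$ which is split along $N$, that is, an extension of diagrams of
$\cQ$ by $\cK(-N)$. Put $\cN=\cQ^\vee\otimes\cK(-N)$. The fibre is the kernel of
the map $\wp=j-t\sigma$ from the stack of $\cN$-torsors on $C$ to the stack of
$\cN^+$-torsors. The map $j$ is smooth of relative dimension $k$, the length of
$\cN^+/\cN$, and $t\sigma$ has zero differential. So $\wp$ is smooth of relative
dimension $k$.

(c) The automorphism group of a point of the fibre is the finite group
$\ker(\wp|H^0)$. The group of isomorphism classes is an extension of
\[
\cG=\ker\bigl(\wp:H^1(\cN)\to H^1(\cN^+)\bigr)
\]
by the connected unipotent group $\coker(\wp|H^0)$. A smooth connected
unipotent group over an algebraically closed field is an affine space. So it is
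enough to prove that $\cG$ is connected.

On $H^1$ the map $j$ is surjective, so $\wp$ is smooth and surjective. Let
$\chi:\cG\to\F_q$ be an $\F_q$-linear homomorphism. Extend it to an
$\F_q$-linear polynomial $a$ on $H^1(\cN)$. Then $a-a^q$ vanishes on $\cG$, so
$a-a^q=\mu\circ\wp$ for an $\F_q$-linear polynomial $\mu$. Adding $b\circ\wp$ to
$a$ adds $b-b^q$ to $\mu$, so we may take $\mu$ to be a linear form. Comparing
degrees, $a$ is linear as well, and
\begin{equation}\label{char}
\chi=\mu j|_\cG,\qquad \mu t=\sg(\mu j).
\end{equation}
By Serre duality the second equation says that $\mu$ is a morphism of diagrams
$\cK\to\cQ\otimes\Omega(N)$. Hence $\mu=0$ and $\chi=0$.
\end{proof}

\section{The Chow groups of a horocycle}

Fix distinct places $v_0,v_1$ in the support of $N$. Let $N_0$ and $N_1$ be
the parts of $N$ at these places.

\subsection{Horocycles of covectors}

Let $J\subset P(\OO_{v_0})$ be the subgroup of matrices which are upper
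unipotent modulo $\PP_{v_0}$. Let $\theta$ be a \emph{generic} character of $J$.
By this we mean $\theta(\gamma)=\psi(\sum_i\gamma_{i,i+1})$, where $\psi$ is a
non-trivial character of the residue field. Let $\bar J$ be the image of $J$ in
$GL_n(\OO_{N_0})$, and put
\[
\epsilon=\frac1{|\bar J|}\sum_{\gamma\in\bar J}\theta(\gamma)^{-1}\gamma_* .
\]
This is an idempotent acting on cycles and on chains.

Let $\cL$ be a line bundle on $C$, trivialized along $N_0$. Let $\cH$ be the
stack of pairs $(\cE,\lambda)$, where $\cE\in\Sht_n^+$ and
$\lambda:\cE\to\cL$ is a morphism of diagrams with $\lambda\iota=e_n^\vee$ on
$N_0$. It is finite over $\Sht_n^+$, and $P(\OO_{N_0})$ acts on it.

\begin{thm}\label{van}
Let $b$ be a point of $\Lambda$ other than the $\Gamma_i$ with $i<0$. Then
\[
\epsilon\cdot CH(\cH_b\times B_b)=0 .
\]
\end{thm}

\begin{proof}
We drop the subscript $b$. Let $\cH_k(c)$ classify the points of $\cS_k(c)$
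together with a morphism $\lambda:\cQ\to\cL$ satisfying the condition on $N_0$.
It is finite over $\cH$. By Lemma~\ref{image}, $\cH_1(\deg\cL)$ maps onto $\cH$.
So it suffices to prove that, for all $k\geq1$ and all $c$,
\begin{center}
$\epsilon$ kills the image of $CH(\cH_k(c)\times B)$ in $CH(\cH\times B)$.
\end{center}
We use descending induction on $k$. For $k=n$ the stack is empty.

Let $\cH^\circ\subset\cH_k(c)$ be the locus on which there is no non-zero
morphism $\cK\to\cQ\otimes\Omega(N)$. It is open by Lemma~\ref{hom}, and stable
under $P(\OO_{N_0})$. We claim that
\begin{equation}\label{open}
\epsilon\cdot CH(\cH^\circ\times B)=0 .
\end{equation}
Decompose $\cH^\circ=\coprod_W\cH_W^\circ$. Let $\M^\circ_W$ be the
corresponding stack of triples $(\cK,\cQ,\lambda)$ with level structures. By
Lemma~\ref{strata}, the map $\cH^\circ_W\times B\to\M^\circ_W\times B$ is smooth
and of finite type, and the Chow group of each fibre is spanned by its
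fundamental class. It follows, by induction on the dimension of the image of a
cycle, that pull-back along this map is surjective on Chow groups.

Let $W_0$ be the component of $W$ at $v_0$, and put
\[
U_W=1+\Hom(\OO_{N_0}^n/W_0,\,W_0).
\]
Since $\lambda$ kills $\cK$, we have $W_0\subset\ker e_n^\vee$, and hence
$U_W\subset P(\OO_{N_0})$. The group $U_W$ acts on $\cH_W^\circ$ over
$\M_W^\circ$. It therefore acts trivially on $CH(\cH_W^\circ\times B)$. So
\eqref{open} will follow once we know that $\theta$ is non-trivial on
$\bar J\cap U_W$.

This can be checked over the residue field, because $\bar J$ is the full
inverse image in $P(\OO_{N_0})$ of the upper unipotent group. By the Bruhat
decomposition, after conjugating by that group we may assume that the reduction
of $W_0$ is spanned by the $e_i$ with $i$ in some set $I$. The set $I$ is not
empty, as $k<n$, and it does not contain $n$. So there is an $i\in I$ with
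$i+1\notin I$ and $i+1\le n$. The root group in position $(i,i+1)$ lies in the
reduction of $U_W$, and $\theta$ is non-trivial on it. This proves \eqref{open}.

Now let $z$ be a cycle on $\cH_k(c)\times B$. By \eqref{open}, $\epsilon z$ is
rationally equivalent to a cycle $z'$ supported outside $\cH^\circ\times B$. As
$\epsilon$ is idempotent, $\epsilon z\sim\epsilon z'$. At a point outside
$\cH^\circ$, let $\cK'$ be the kernel of a non-zero morphism
$\cK\to\cQ\otimes\Omega(N)$. By Lemma~\ref{image}, $\cK/\cK'$ is constant. Hence
$\cE/\cK'$ is constant, of rank greater than $k$, with slopes at most
$c'=c+|\deg\Omega(N)|$. So the image of $z'$ in $\cH\times B$ is a sum of
push-forwards from the $\cH_{k'}(c')\times B$ with $k'>k$. By induction it is
killed by $\epsilon$.
\end{proof}

\subsection{Horocycles of vectors}

Let $\cH'$ be the stack of pairs $(\cE,s)$, where $\cE\in\Sht_n^-$ and $s$ is a
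section of $\cE^-$ with $js=\sg(ts)$ and $ts=\iota e_l$ on $N_1$. Let $J_1$ be
the analogue of $J$ at $v_1$, with a generic character $\theta_1$. Let
$(J',\theta')$ be the image of $(J_1,\theta_1)$ under
$\gamma\mapsto w\,{}^t\gamma^{-1}w$, and let $\epsilon'$ be the corresponding
idempotent. The group $J'$ fixes $e_l$. Dualizing Theorem~\ref{van} gives:

\begin{cor}\label{van2}
If $b$ is not one of the $\Gamma_i$ with $i>0$, then
$\epsilon'\cdot CH(\cH'_b\times B_b)=0$.
\end{cor}

Both results apply at $\Gamma_0$, the first in the model $Y^+$ and the second in
the model $Y^-$. Since $v_0\ne v_1$, the idempotents $\epsilon$ and $\epsilon'$
commute, and each of them acts on both $\cH$ and $\cH'$.

Over $\KK$, a covector $\lambda$ or a vector $s$ for $\cE$ gives one for each of
the two partial Frobenius transforms of $\cE$. So $\Fr$ lifts to universal
homeomorphisms of $\cH_\KK\times B_\KK$ and $\cH'_\KK\times B_\KK$, which commute
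with $\epsilon$ and $\epsilon'$.

\section{Modular units and Rankin--Selberg cycles}

Fix a rational differential $\omega$ with simple poles at $v_0$ and $v_1$. Let
$\psi=\prod\psi_v$ be the character $a\mapsto\psi_0(\sum_v\mathrm{Tr}\,
\mathrm{res}_v(a\omega))$ of $\A/K$. We also write $\psi$ for the standard
character which it defines on upper unipotent matrices. Assume that the support
of $N$ contains that of $\dv\omega$, and that $\dv\omega+N\ge0$. We define
$\theta$ by $\psi_{v_0}$ and $\theta_1$ by $\psi_{v_1}^{-1}$.

\subsection{A modular unit}

This paragraph is needed only when $m=n$. Let $V=\OO_N^n$. The residue pairing
identifies its $\F_q$-dual with $V^*=\Hom(V,\Omega(N)|_N)$. For $a\in V\setminus0$,
let $Z_a$ be the stack of pairs $(\cE,s)$, where $\cE\in\Sht_n^+$ and
$s:\OO\to\cE$ is a morphism of diagrams with $s|_N=\iota a$. For $b\in V^*$, let
$Z^*_b$ be the stack of pairs $(\cE,\lambda)$, where $\lambda:\cE\to\Omega(N)$ is a
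non-zero morphism with $\lambda\iota=b$. We use the same symbols for their
push-forwards to $\Sht_n^+$.

These stacks contain no component of the fibre over any point of $\Lambda$ other
than the $\Gamma_i$ with $i\ne0$. This follows from Lemma~\ref{image},
Lemma~\ref{strata}(b) and their duals. Over $\Gamma_0$ we also use that the two
models agree outside $\cT^\pm$, which has dimension $n-1<2n-2$.

For a function $f$ on $V$ put $\hat f(b)=\sum_af(a)\psi_0(\langle b,a\rangle)$.

\begin{prop}\label{unit}
Each $Z_a$ is, \'etale locally, a disjoint union of Cartier divisors. Suppose that
$f(0)=\hat f(0)=0$. Then there is a rational function $\Theta_f$ on $\Sht_n^+$,
with exponents in $\Q(\mu_p)$, such that $\Fr^*\Theta_f=\Theta_f^{\,q}$ and such
that, on the part where $\deg\cE=d$,
\begin{equation}\label{divtheta}
\dv\Theta_f=\sum_af(a)Z_a+c_d\sum_b\hat f(b)Z_b^*
\end{equation}
for a constant $c_d$.
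\end{prop}

\begin{proof}
{\bf Step 1: a universal case.} Let $r\geq1$. Let $X$ be the variety of pairs
$(j,t)$ of $r\times(r+1)$ matrices of rank $r$. The equation $ju=tu^{(q)}$ defines
a smooth group scheme $\cG\to X$ of relative dimension one. Put
\[
X'=\{(j,t,\mu):\ \mu\ne0,\ \mu t=(\mu j)^{(q)}\}.
\]
For fixed $(j,\mu)$ this is a system of $r+1$ independent linear equations in $t$.
So $X'$ is smooth and irreducible of dimension $\dim X-1$. It is finite over $X$
because $j$ has rank $r$, and unramified because $t$ has rank $r$. Its image is a
prime divisor $X_0$. For the system
\[
u_0=u_0^q,\qquad u_{i+1}=u_i^q\quad(1\le i<r)
\]
the solutions $\mu$ form a single $\F_q$-line. By semicontinuity the same holds at
the generic point of $X_0$.

By \eqref{char}, the geometric fibres of $\cG$ outside $X_0$ are connected, hence
isomorphic to $\Ga$. At the generic point of $X_0$ the identity component is
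$\{\mu ju=0\}$, and $\F_q^\times$ permutes the other geometric components
transitively. Let $\cG_0$ be the closure of that identity component.

Choose $z\in\F_q(\cG)^\times\otimes\Q$ whose divisor on the generic fibre is the
zero section $[0]$. It is unique up to a function on $X$, and so it is invariant
under $\F_q^\times$. Locally on $X$ we can therefore normalize it so that
\begin{equation}\label{divz}
\dv z=[0]+\alpha\,\cG_0,
\end{equation}
where $\alpha\in\Q$ depends only on $r$. Note that $(q-1)\cG_0$ is the push-forward
of the open and closed subscheme $\{\mu ju=0\}$ of $\cG\times_XX'$.

{\bf Step 2: the function.} Work on a bounded open substack on which $\deg\cE=d$.
Suppose first that $N$ is so large that $H^0(\cE^+(-N))$ vanishes there and
$H^1(\cE^+(-N))$ does not. Then $H^1(\cE(-N))$ and $H^1(\cE^+(-N))$ are vector
bundles of ranks $r+1$ and $r$, and $j$ and $t$ induce surjections. Choosing bases
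locally gives a map to $X$. Let $\cG(\cE)$ be the pull-back of $\cG$.

For $a\in V$, the coboundary of $\iota a$ is a section $u_a$ of $\cG(\cE)$. It
vanishes exactly where $\iota a$ extends to a section $s$ of $\cE$. Such an $s$ is
unique. It is a morphism of diagrams, because $js-t\,\sg s$ lies in
$H^0(\cE^+(-N))$. So $u_a^*[0]=Z_a$ for $a\ne0$. By Serre duality the pull-back of
$X'$ is $\coprod_bZ^*_b$, and on $Z_b^*$ we have $\mu ju_a=\pm\langle b,a\rangle$.
Hence \eqref{divz} gives
\[
\dv z(u_a)=Z_a+\frac{\alpha}{q-1}\sum_{\langle b,a\rangle=0}Z_b^* .
\]
Put $\Theta_f=\prod_{a\ne0}z(u_a)^{f(a)}$. Since $\sum f(a)=0$, this can be computed
with any coordinate $z$ on the geometric generic fibre $\cG(\cE)\cong\Ga$. So it does
not depend on our choices. We have
\[
\sum_{a:\ \langle b,a\rangle=0}f(a)=\frac1q\sum_{c\in\F_q^\times}\hat f(cb),
\]
and $Z^*_{cb}=Z^*_b$ as cycles. This gives \eqref{divtheta} with $c_d=\alpha/q$.

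{\bf Step 3: change of level.} Let $N'$ be a multiple of $N$. The map
$\cG_{N'}(\cE)\to\cG_N(\cE)$ is an \'etale isogeny whose kernel consists of the $u_a$
with $a\equiv0\bmod N$. A coordinate on the target pulls back to a multiple of the
product of the translates of a coordinate on the source. So $\Theta_f$ is unchanged if
we raise the level and pull back $f$. The first sum in \eqref{divtheta} is also
unchanged, and the second is multiplied by a non-zero constant.

On any bounded open substack we may therefore define $\Theta_f$ by raising the level and
descending along the Galois cover. These functions glue. The constants $c_d$ obtained on
an increasing sequence of bounded open substacks agree as soon as the second sum is
non-zero.

{\bf Step 4: the partial Frobenius.} Work at a geometric generic point, with $N$ large.
The map $u\mapsto ju=t\,\sg u$ is a homomorphism $\cG(\cE)\to\cG(\Fr\cE)$ which carries
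$u_a$ to $u_a$. It is the relative Frobenius followed by $t$. A point of $\sg\cG(\cE)$
which is killed by $t$ is also killed by $\sg j$. The exact sequence
\[
0\to\sg\cE\to\cE^+\oplus\sg\cE^+\to\cE^++\sg\cE^+\to0,
\]
twisted by $-N$, shows that $(t,\sg j)$ is injective on $H^1$. So
$t:\sg\cG(\cE)\to\cG(\Fr\cE)$ is a closed immersion, and hence an isomorphism. Our
homomorphism is thus $z\mapsto z^q$ in suitable coordinates, and
$\Fr^*\Theta_f=\Theta_f^{\,q}$.
\end{proof}

We now fix $f=\prod_{v|N}f_v$. Trivialize $\Omega(N)$ along $N$. Let $f_{v_1}$ be the
characteristic function of $e_n$. For $v\ne v_1$, let $f_v$ be the function such that
$\hat f_v$ is the characteristic function of $e_n^\vee$. Then $f(0)=\hat f(0)=0$.

\subsection{The Rankin--Selberg cycle}

We define a stack $Z\to Y^+$, a locally constant function $\kappa$ on $Z$, and a groupoid
$\cB_Z\to\cB_n\times\cB_m$, written $h\mapsto(g_h,g'_h)$.

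\medskip\noindent{\bf The case $m<n$.} Let $U'$ be the unipotent radical of the standard
parabolic subgroup of type $(m+1,1,\dots,1)$. Let $H=U'\rtimes GL_m$, with $GL_m$ in the
upper left corner. We take for $Z$ the stack of $H$-shtukas of level $N$. It classifies
pairs $(\cE,\cF)\in Y^+$ with an exact sequence of diagrams
\[
0\to\cF\oplus\OO\to\cE\to\cQ\to0
\]
and a full flag in the constant diagram $\cQ$ whose graded pieces are identified with
$\OO$. Along $N$, the level structures must carry these data to the standard ones. The
constant diagram $\cE/\cF$ is a unipotent bundle with level structure, so it is
represented by an ad\`elic upper unipotent matrix $u$ of size $n-m$. We put
$\kappa=\psi(u)^{-1}$ and $\cB_Z=H(K)\backslash H(\A)/(H(\A)\cap K(N))$.

The last graded piece of $\cQ$ gives a covector on $\cE$, and the summand $\OO$ gives a
vector. So $Z_\KK\to Y_\KK$ factors through both $\cH_\KK\times B_\KK$ (with $\cL=\OO$) and
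$\cH'_\KK\times B_\KK$.

\medskip\noindent{\bf The case $m=n$.} We take $Z=\coprod_{a\neq0}Z_a$, mapped to the
diagonal of $Y^+$, and $\kappa=f(a)$ on $Z_a$. The groupoid $\cB_Z$ consists of the pairs
$(g,s)$ with $s\in H^0(\cE_g)$ and $s|_N\ne0$, and $g_h=g_h'=g$. In this case we use
$\cL=\Omega(N)$. By the choice of $f$, the first sum in \eqref{divtheta} comes from $\cH'$
over $\KK$, and the second comes from $\cH$.

\medskip
In both cases let $z_d$ be the push-forward to $Y_\KK$ of the fundamental cycle of the part
of $Z_\KK$ where $\deg\cE=d$, weighted by $\kappa$.

\begin{prop}\label{cycle}
\begin{itemize}
\item[(a)] Over $R$, the map $Z\to Y^+$ is finite and unramified. Every component of $Z$
has codimension $D+1$ and meets the generic fibre.
\item[(b)] The scheme-theoretic inverse image of $\cT^+\times B$ in $Z$ is fibred over
$\cB_Z$. Its fibre at $h$ maps isomorphically onto $\CP^+_{g'_h}$ in $B$. The stack $Z$ is
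regular along this inverse image.
\item[(c)] $\Fr^*z_{d+1}=q^mz_d$.
\end{itemize}
\end{prop}

\begin{proof}
(a) For $m=n$ this was shown in section~5.1. Let $m<n$. The choice of $\cQ$ is finite and
unramified by Lemma~\ref{strata}(a), and the choice of its flag is finite \'etale. A morphism
$\cF\oplus\OO\to\ker(\cE\to\cQ)$ which is standard along $N$ is injective. It is therefore an
isomorphism exactly when the degrees agree. So Lemma~\ref{hom} gives the first assertion. By
Lemma~\ref{strata}(b), $Z$ is smooth over $R$ of relative dimension $(2m-2)+(n-m-1)=D-1$.

(b) On the inverse image, $\cE\cong\sg\cE$ compatibly with all the extra data. These data are
then constant and give an object $h$ of $\cB_Z$. What remains is the choice of $\cF^+$, which
determines $\cE^+$.

For $m<n$ we have seen that $Z$ is regular. For $m=n$, the inverse image is regular and has
codimension $n-1$ in $Z$. It is the zero scheme of the map $\beta$ of Lemma~\ref{blow}. On $Z$
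this map kills $s(x)$, and $s(x)\ne0$ along the inverse image since $x$ is not a closed point
of $C$. So the inverse image is cut out by $n-1$ equations, and $Z$ is regular along it.

(c) Both partial Frobenius maps lift to $Z_\KK$ and preserve $\kappa$. We compute the degree of
$\Fr$ on $Z_\KK$ as in section~3.3. The subsheaf $\cE\subset\cE^+$ must now contain the given
vector, which does not vanish at $y$ by the dual of Lemma~\ref{image}. When $m<n$ it must also
satisfy the open condition of not containing $\cF^+$. These subsheaves form a smooth variety of
dimension $n-1$. So $\Fr_*z_d=q^{n-1}z_{d+1}$, and $D+1-(n-1)=m$.
\end{proof}

\section{The Rankin--Selberg $L$-function}

For cusp forms $\phi$ on $\cB_n$ and $\phi'$ on $\cB_m$, put
\[
I_d(\phi,\phi')=\sum_{h\in\cB_Z,\ \deg h=d}
\frac{\kappa(h)\,\phi(g_h)\,\phi'(g'_h)}{|\Aut h|}.
\]
The sum is finite, because a cusp form has finite support in each degree.

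Let $\pi,\pi',v_1$ be as in Theorem~\ref{main}. Choose $v_0\neq v_1$ at which $\pi$ and $\pi'$ are
unramified, and choose $\omega$ as in section~5. Let $S\not\ni v_1$ be any finite set such that
$S\cup T$ contains the support of $\dv\omega$ and the ramified places of $\pi$ and $\pi'$. This is
the meaning of ``sufficiently large'' in the theorem.

\begin{thm}\label{zeta}
There exist $N$ with support $S\cup T$, forms $\phi\in\pi$ and $\phi'\in\pi'$ of level $N$, a
constant $c\ne0$ and an integer $d_0$ with the following properties. The form $\phi$ transforms by
$\theta$ under $J$ and by $\theta'$ under $J'$, and for $\mathrm{Re}(s)\gg0$
\begin{equation}\label{zetaeq}
\sum_{d}I_d(\phi,\phi')\,q^{d(s-1+\frac{n-m}2)}=c\,q^{d_0s}L_{S,T}(s,\pi\times\pi').
\end{equation}
\end{thm}

\begin{proof}
We use the Rankin--Selberg theory of \cite{jpss}; see also \cite{co} and \cite[App.~B]{la2}. Take
$\phi$ and $\phi'$ with factorizable Whittaker functions $\prod W_v$ and $\prod W'_v$, relative to
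$\psi$ and $\psi^{-1}$ respectively. Below, a \emph{monomial} is a non-zero multiple of an integral
power of $q^{s}$.

Suppose that $m<n$. The counting measure on $\cB_Z$ comes from a left Haar measure on $H(\A)$. At
$ug$, with $u\in U'(\A)$ and $g\in GL_m(\A)$, this measure is $|\det g|^{-(n-m-1)}du\,dg$. So, up to
a constant, the left side of \eqref{zetaeq} is
\[
\int_{GL_m(K)\backslash GL_m(\A)}\int_{U'(K)\backslash U'(\A)}
\phi(ug)\psi(u)^{-1}\phi'(g)|\det g|^{s-\frac{n-m}2}\,du\,dg .
\]
This unfolds to the product of the local integrals
\[
\Psi_v(s)=\int W_v\begin{pmatrix}g&\\&1_{n-m}\end{pmatrix}W'_v(g)
|\det g|^{s-\frac{n-m}2}dg ,
\]
taken over $GL_m(K_v)$ modulo its upper unipotent subgroup.

Suppose that $m=n$. Riemann--Roch and Serre duality give
\[
\sum_{s\in H^0(\cE_g)}f(\iota^{-1}s)=q^{\chi(\cE_g(-N))}
\sum_{\lambda:\,\cE_g\to\Omega(N)}\hat f(\lambda\iota)
=q^{\chi(\cE_g(-N))}\sum_{\xi\in K^n\setminus0}\Phi(\xi g).
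\]
Here $\Phi(\xi)=\hat f(\xi\omega)$ if the ad\`elic row $\xi\omega$ has entries in $\Omega(N)$, and
$\Phi(\xi)=0$ otherwise. The exponent $\chi(\cE_g(-N))$ is $d$ plus a constant. So, up to a constant,
the left side of \eqref{zetaeq} is the integral of
$\phi(g)\phi'(g)\sum_\xi\Phi(\xi g)|\det g|^s$. This unfolds to the product of the
\[
\Psi_v(s)=\int_{U(K_v)\backslash GL_n(K_v)}W_v(g)W'_v(g)\Phi_v(e_n^\vee g)|\det g|^s\,dg .
\]

We now choose the local vectors. Restriction to $P(K_v)$ is injective on the Whittaker model of
$\pi_v$. Its image contains every smooth $(U,\psi_v)$-equivariant function with compact support
modulo $U$ (\cite{bz}, \cite{js}). The level $N$ is chosen last, so large that it fixes all the
vectors. When $m=n$ and $v\in S$, the function $\Phi_v$ is then the characteristic function of a small
ball around a multiple of $e_n^\vee$. Hence $\Psi_v$ is a monomial times
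$\int_{U\backslash P}W_vW_v'|\det|^{s-1}$.

\medskip\noindent{\bf Case 1: $v\notin S\cup T$.} The normalized spherical vectors give
$\Psi_v(s)=L_v(s)$.

\medskip\noindent{\bf Case 2: $v\in S$, $v\ne v_0$.} Take $W'_v(1)\neq0$. Let $W_v|_P$ be supported on
$U\cdot P_0$ and equal to $1$ on $P_0$, where $P_0$ is a sufficiently small compact open subgroup of
$P(K_v)$. Then $\Psi_v$ is a monomial.

\medskip\noindent{\bf Case 3: $v=v_0$.} The character $\psi_v$ is trivial on $\PP_v$ and not on $\OO_v$,
and it agrees with $\theta$ on $U\cap J$. Let $W_v|_P$ be supported on $UJ$ and equal to $\theta$ on $J$.
By injectivity of restriction, $W_v$ transforms by $\theta$ under $J$. We have $UJ=UJ^-$, where $J^-$ is
the lower triangular part of $J$, and $W_v=1$ on $J^-$.

Let $\varpi$ be a uniformizer and $\delta=\mathrm{diag}(\varpi^{m-1},\dots,\varpi,1)$. Let $W^0$ be the
normalized spherical Whittaker function of $\pi'_v$ for the unramified character
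$\psi_v^{-1}(\varpi\,\cdot\,)$. Put $W'_v(g)=W^0(\delta^{-1}g\delta)$. This lies in the
$\psi_v^{-1}$-Whittaker model of $\pi_v'$, and it equals $1$ on the lower triangular matrices in
$GL_m(\OO_v)$. So the integrand is constant on its support, and $\Psi_v$ is a monomial.

\medskip\noindent{\bf Case 4: $v=v_1$.} Put $\widetilde W(g)=W(w_0\,{}^tg^{-1})$, where $w_0$ is the
antidiagonal permutation matrix, and put $W^*(g)=\widetilde W_v(gw)$. Choose $W^*$ and
$\widetilde W'_v$ as in Case~3, for the contragredient representations and with $\psi_v$ inverted. Then
$W_v$ transforms by $\theta'$ under $J'$.

The local functional equation says that $\pm\gamma(s,\pi_v\times\pi'_v,\psi_v)\Psi_v(s)$ equals a dual
integral. For $m<n$ the dual integral is
\[
\iint W^*\begin{pmatrix}g&&\\ \xi&1_{n-m-1}&\\&&1\end{pmatrix}
\widetilde W'_v(g)\,|\det g|^{1-s-\frac{n-m}2}\,d\xi\,dg .
\]
The matrix lies in $UJ_1^-$ exactly when it lies in $J_1^-$ after multiplying $g$ on the left by an upper
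unipotent matrix. So this integral is a non-zero constant. For $m=n$ the dual integral is $\Psi_v(1-s)$,
formed with $\widetilde W_v$, $\widetilde W'_v$ and the Fourier transform of $\Phi_v$. That Fourier
transform is a multiple of the characteristic function of a small ball around $\pm e_n^\vee$. So the dual
integral is a monomial, as in Case~3.

Since $\pi_v$ and $\pi_v'$ are unramified, $L(1-s,\widetilde\pi_v\times\widetilde\pi'_v)$ is a monomial
times $L_v(s-1)$. Hence $\Psi_v(s)$ is a monomial times $L_v(s)/L_v(s-1)$.

\medskip
The product of the four cases is \eqref{zetaeq}.
\end{proof}

\section{Elements in $K$-theory}

\subsection{The group $K_1$ and its boundary maps}

The group $H^{2D+1}_\M(Y_\KK,\Q(D+1))$ consists of the chains of codimension $D$ with zero divisor,
modulo tame symbols. On a smooth scheme of finite type this is the usual description of motivic
cohomology, and the group is a graded piece of $K_1$.

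Let $\zeta$ be any chain of codimension $D$ on $Y_\KK$, and let $b$ be a closed point of $\Lambda$. Over the
local ring at $b$, the divisor of $\zeta$ on $Y^\pm$ is the closure of its generic divisor plus a cycle on the
fibre. We denote the class of this cycle by
\[
\partial_b^\pm\zeta\in CH^D(Y_b^\pm).
\]
For $b\ne\Gamma_0$ the sign is irrelevant. For $b=\Gamma_0$ we omit the subscript.

Say that a chain is \emph{of type $\cH$} if it is the push-forward of a chain on $\cH_\KK\times B_\KK$ fixed by
$\epsilon$. Define \emph{type $\cH'$} in the same way with $\epsilon'$. By section~4.2, both types are preserved
by $\Fr^*$ and its inverse.

\begin{lem}\label{unram}
If $\xi$ is of type $\cH$, then $\partial_b^+\xi=0$ unless $b=\Gamma_i$ with $i<0$. If $\xi'$ is of type $\cH'$,
then $\partial_b^-\xi'=0$ unless $b=\Gamma_i$ with $i>0$.
\end{lem}

\begin{proof}
The map $\cH\times_\Lambda B\to Y^+$ is finite, so push-forward along it commutes with taking divisors. Thus
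$\partial_b^+\xi$ is the image of a cycle on $\cH_b\times B_b$ which is fixed by $\epsilon$. It vanishes by
Theorem~\ref{van}. The second assertion follows in the same way from Corollary~\ref{van2}.
\end{proof}

\subsection{Regulators}

For $(g,g')\in\cB_n\times\cB_m$, the variety $\CP_g^-\times\CP_{g'}^+$ is complete, has dimension $D$, and maps to
the fibre of $Y^-$ over $\Gamma_0$. We define
\[
\reg(\zeta)(g,g')=\frac{(-1)^D}{nm}\,\deg\bigl(\partial^-\zeta\,|_{\CP_g^-\times\CP^+_{g'}}\bigr).
\]
By Lemma~\ref{blow}, $(-1)^Dnm$ is the self-intersection number of this variety. So if $\partial^-\zeta$ is a
combination of these varieties, then $\reg(\zeta)$ is the function of coefficients.

The map of $\Lambda$ which underlies $\Fr$ carries $\Gamma_i$ to $\Gamma_{i+1}$. We define the regulator at
$\Gamma_i$ by transport:
\[
\reg_i(\zeta)=\reg\bigl((\Fr^*)^i\zeta\bigr),\qquad i\in\ZZ .
\]
If $\zeta$ is supported in finitely many degrees, we can pair with cusp forms:
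\[
\langle\reg(\zeta),\phi\otimes\phi'\rangle=
\sum_{g,g'}\frac{\reg(\zeta)(g,g')\,\phi(g)\,\phi'(g')}{|\Aut g|\,|\Aut g'|}.
\]

The next lemma measures the difference between the two models.

\begin{lem}\label{flop}
Let $\zeta$ be a chain on $Y_\KK$, supported in finitely many degrees, with $\dv\zeta=\epsilon\epsilon'z_d$ and
$\partial^+\zeta=0$. Let $\phi$ and $\phi'$ be cusp forms, and suppose that $\phi$ transforms by $\theta$ under $J$
and by $\theta'$ under $J'$. Then
\[
\langle\reg(\zeta),\phi\otimes\phi'\rangle=I_d(\phi,\phi').
\]
\end{lem}

\begin{proof}
Work over $R$. Each value of $\reg(\zeta)$ can be computed on a bounded open substack and after raising the level.
So in computing it we may treat $Y^\pm$ as schemes, essentially smooth over $\F_q$. By Lemma~\ref{blow} there is a
common blow-up $p_\pm:\widetilde Y\to Y^\pm$, with centres $\cT^\pm\times B$.

Let $\bar z^\pm$ be the closure of $\epsilon\epsilon'z_d$ in $Y^\pm$. Let $A^\pm$ be the union of its support and the
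special fibre. The complements of $A^+$ and $A^-$ are the same scheme, and on it $\zeta$ defines a class in
$H_\M^{2D+1}(\,\cdot\,,\Q(D+1))$. In the localization sequence \cite{bl}, the boundary of this class is
$\bar z^\pm+\partial^\pm\zeta$. It lies in the Chow group of codimension $D+1$ with supports in $A^\pm$. That group is
the direct sum of $CH^D(Y^\pm_{\Gamma_0})$ and the vector space with basis the components of $\bar z^\pm$.

The boundary map commutes with pull-back by $p_+$ and with push-forward by $p_-$. Since $\partial^+\zeta=0$, we get
\begin{equation}\label{flopeq}
\bar z^-+\partial^-\zeta=p_{-*}\,p_+^{\,!}\,\bar z^+ .
\end{equation}
By Proposition~\ref{cycle}(a), $\bar z^+$ is obtained by applying $\epsilon\epsilon'$ to the weighted push-forward of
the part of $Z$ of degree $d$. Let $Z_\cT$ be the inverse image of the centre in $Z$. It is fibred over $\cB_Z$ with
fibres $\CP^+_{g'_h}$. Its own inverse image $Z_\cT'$ in the exceptional divisor has fibres
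$\CP^-_{g_h}\times\CP^+_{g'_h}$, whose dimension $D$ is that of $Z$. So in the blow-up formula \cite[Thm.~6.7]{fu} only
the leading term of the Segre class of $Z_\cT$ in $Z$ contributes. By Proposition~\ref{cycle}(b) that term is
$[Z_\cT]$. Hence
\[
p_+^{\,!}[Z]=[\widetilde Z]+[Z'_\cT],
\]
where $\widetilde Z$ is the strict transform.

Substitute this in \eqref{flopeq}. The strict transform accounts for $\bar z^-$. The map $p_-$ sends the fibre of
$Z'_\cT$ at $h$ isomorphically onto $\CP^-_{g_h}\times\CP^+_{g'_h}$. So $\reg(\zeta)$ is obtained by pushing forward
the function $\kappa$ from the part of $\cB_Z$ of degree $d$, and then applying $\epsilon\epsilon'$. The assumption on
$\phi$ says that applying $\epsilon\epsilon'$ does not change the pairing with $\phi\otimes\phi'$.
\end{proof}

\subsection{The element $\Xi_d$}

Fix $d$. All the chains below are taken on the part of $Y_\KK$ where both shtukas have degree $d$. Let $\Delta_d$ be the
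diagonal of that part when $m=n$, and put
\[
u_d=0\quad(m<n),\qquad u_d=\epsilon\epsilon'(\Delta_d,\Theta_f)\quad(m=n).
\]
By section~5.1, $\partial_b^+u_d=0$ unless $b=\Gamma_i$ with $i\ne0$. We also have
\begin{equation}\label{fru}
\Fr^*u_{d+1}=q^mu_d .
\end{equation}
Indeed, for $m=n$ section~3.3 gives $\Fr^*\Delta_{d+1}=q^{n-1}\Delta_d$, and $\Fr^*\Theta_f=\Theta_f^{\,q}$.

By section~5.2, the cycle $\epsilon\epsilon'z_d$ is the push-forward of a cycle on $\cH'_\KK\times B_\KK$ fixed by
$\epsilon'$. Likewise $\epsilon\epsilon'z_d-\dv u_d$ is the push-forward of a cycle on $\cH_\KK\times B_\KK$ fixed by
$\epsilon$. Apply Theorem~\ref{van} and Corollary~\ref{van2} at the generic point of $\Lambda$. We obtain chains $\xi$ of
type $\cH$ and $\xi'$ of type $\cH'$ with
\begin{equation}\label{two}
\dv(\xi+u_d)=\epsilon\epsilon'z_d=\dv\xi' .
\end{equation}
Therefore
\[
\Xi_d=\xi+u_d-\xi'
\]
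is an element of $H^{2D+1}_\M(Y_\KK,\Q(D+1))\otimes\Q(\mu_p)$. Its construction involves $\pi$ and $\pi'$ only through the
choice of the level and of $v_0$, $v_1$, $\omega$.

\section{The main result}

\begin{thm}\label{final}
The boundary of $\Xi_d$ vanishes at every closed point of $\Lambda$ other than the $\Gamma_i$. Let $\phi$ and $\phi'$ be cusp
forms of level $N$, and suppose that $\phi$ transforms by $\theta$ under $J$ and by $\theta'$ under $J'$. Then for every
$i\in\ZZ$
\[
\langle\reg_i(\Xi_d),\phi\otimes\phi'\rangle=q^{mi}\,I_{d-i}(\phi,\phi').
\]
\end{thm}

\begin{proof}
The first assertion follows from Lemma~\ref{unram} and the vanishing of $\partial_bu_d$.

For the second, apply $q^{-mi}(\Fr^*)^i$ to \eqref{two}. By Proposition~\ref{cycle}(c) and \eqref{fru},
\[
q^{-mi}(\Fr^*)^i\,\Xi_d=\xi_i+u_{d-i}-\xi'_i,\qquad \dv(\xi_i+u_{d-i})=\epsilon\epsilon'z_{d-i},
\]
where $\xi_i$ is of type $\cH$ and $\xi_i'$ is of type $\cH'$. By Lemma~\ref{unram} we have $\partial^-\xi_i'=0$, so $\xi'_i$
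does not contribute to the regulator. We also have $\partial^+(\xi_i+u_{d-i})=0$. Now apply Lemma~\ref{flop} to
$\zeta=\xi_i+u_{d-i}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $N$, $\phi$, $\phi'$ and $d_0$ from Theorem~\ref{zeta}, and put $\Xi=\Xi_{d_0}$. By Theorem~\ref{final}, the left side
of \eqref{formula} is
\[
q^{-d_0(s-m)}\sum_dI_d(\phi,\phi')\,q^{d(s-m)} .
\]
We have $s-m=(s-\frac D2)-1+\frac{n-m}2$. So by \eqref{zetaeq} this is a non-zero constant times
$L_{S,T}(s-\frac D2,\pi\times\pi')$. Rescaling $\phi$ makes the constant equal to $1$.
\end{proof}

\subsection{Application to the image of the regulator}

Write $L_{S,T}(s-\frac D2,\pi\times\pi')=L(q^{-s})$. Then $L(X)$ is a polynomial with constant term $1$. Indeed, the complete
$L$-function is a polynomial in $q^{-s}$ unless $\pi'$ is an unramified twist of $\widetilde\pi$ by a power of $|\det|$
(\cite[App.~B]{la2}). In that case its two simple poles are cancelled by the factors at $v_0$ and $v_1$.

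Let $\Pi$ be the finite dimensional space of vectors of level $N$ in $\pi\otimes\pi'$. To a class $\Xi$ with complex
coefficients, supported in finitely many degrees, we attach its total regulator
\[
\mathrm{Reg}(\Xi)=\sum_i\langle\reg_i(\Xi),\,\cdot\,\rangle X^i\ \in\ \Pi^*[[X,X^{-1}]].
\]

\begin{cor}
Every element of $L(X)\cdot\Pi^*[X,X^{-1}]$ is the total regulator of a class whose boundary vanishes at the closed points of
$\Lambda$ other than the $\Gamma_i$. In particular the regulators contain a subspace of $\Pi^*[X,X^{-1}]$ of finite codimension
$\deg L\cdot\dim\Pi$, and each $\reg_i$ maps onto $\Pi^*$.
\end{cor}

\begin{proof}
The Hecke algebra of $GL_n(\A)\times GL_m(\A)$ of level $N$ acts on $Y^-$ by finite \'etale correspondences over $\Lambda$
\cite[I.4]{la1}. They commute with $\Fr$, and on trivial shtukas they are the usual Hecke correspondences. So $\mathrm{Reg}$ is
equivariant. The module $\Pi$ is irreducible, so the Hecke algebra maps onto $\mathrm{End}(\Pi)$. Given $\ell\in\Pi^*$, apply to
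the class of Theorem~\ref{main} a correspondence whose transpose acts on $\Pi$ as $\ell(\,\cdot\,)\,\phi\otimes\phi'$. The result
has total regulator $L(X)\,\ell$. Finally, $\Fr^*$ multiplies the total regulator by $X^{-1}$.
\end{proof}

\end{document}
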